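\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,url,hyperref,fullpage}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mf}{\mathcal{M}_{\mathrm{fin}}}
\newcommand{\sfin}{\sigma_{\mathrm{fin}}}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\Aff}{\mathrm{Aff}}

\begin{document}

\title{Two-color partition regularity of Euler bricks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every two-coloring of the natural numbers admits $x,y,z$ of one color such that $x^2+y^2$, $y^2+z^2$ and $z^2+x^2$ are all perfect squares. The main new ingredient is an entropy argument on the affine group of $\Q$, which controls multiplicative functions along rational functions having a simple linear factor and any number of irreducible quadratic factors.
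\end{abstract}

\maketitle

\section{Introduction}
An \emph{Euler brick} is a triple of positive integers $x,y,z$ for which
$$x^2+y^2,\qquad y^2+z^2,\qquad z^2+x^2$$
are all perfect squares. The smallest is $(44,117,240)$, and parametric families go back to Saunderson and Euler; see \cite[Chapter XIX]{Dickson}. We consider the analogue for bricks of the Erd\H os--Graham problem on monochromatic Pythagorean triples.
\begin{problem}\label{prob:main}
Does every coloring $c:\N\to\{1,\dots,K\}$ admit an Euler brick $(x,y,z)$ with $c(x)=c(y)=c(z)$?
\end{problem}
Join two natural numbers by an edge when the sum of their squares is a square. Frantzikinakis, Klurman, and Moreira \cite{FKM} proved that in every finite coloring of the vertices, some color class contains an edge. Problem~\ref{prob:main} asks for a triangle. Up to scaling, edges are rational points on a conic, whereas triangles are rational points on a K3 surface \cite{Bremner}.

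To our knowledge, Problem~\ref{prob:main} has not been answered for any $K\ge2$. We settle the case $K=2$. Our argument does not extend to $K\ge 3$.
\begin{theorem}\label{thm:main}
For every coloring $c:\N\to\{-1,1\}$ there are infinitely many pairwise non-proportional Euler bricks $(x,y,z)$ with $c(x)=c(y)=c(z)$.
\end{theorem}

We first describe the earlier work on which the proof depends. The two-color problem for Pythagorean triples was solved by computer by Heule, Kullmann, and Marek \cite{HKM}, and an analytic proof is given by Leng \cite{Leng}. We use the reduction made in \cite{Leng}: three signs which are not all equal satisfy
\begin{equation}\label{eq:signs}
c(x)c(y)+c(y)c(z)+c(z)c(x)=-1,
\end{equation}
and averaging this over dilations leaves only pair correlations, which can be expanded in completely multiplicative functions. Averages of such functions along products of linear forms and \emph{one} irreducible quadratic form were studied by Frantzikinakis and Host \cite{FH} in the aperiodic case, and in \cite{FKM, FKM2, FM} in the pretentious case. From \cite{FKM} we take the idea of placing a multiplicative F\o lner variable at the zero of a linear form. From Frantzikinakis and Mountakis \cite{FM} we take the class of finitely supported multiplicative functions, and the use of disjoint ranges of primes for different forms.

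Euler bricks present two further difficulties. Saunderson's family is
\begin{equation}\label{eq:saunderson}
(x,y,z)=\big(u(4v^2-w^2),\ v(4u^2-w^2),\ 4uvw\big),\qquad (u,v,w)=(t^2-1,\,2t,\,t^2+1),
\end{equation}
with face diagonals $w^3$, $v(4u^2+w^2)$ and $u(4v^2+w^2)$. The first difficulty is that each of the ratios $x/y$, $y/z$, $z/x$ has at least three irreducible quadratic factors, so the estimates just cited do not apply. We avoid estimating the quadratic factors at all. Instead we show that, after averaging over the affine group of $\Q$, the part of them which matters has zero entropy, and therefore cannot correlate with a linear factor. This is in the spirit of Rudolph and Weiss \cite{RW} and of Tao's entropy decrement argument \cite{Tao}. Averaging over the affine group was used for Ramsey problems by Bergelson and Moreira \cite{BM}.

The second difficulty is that \eqref{eq:saunderson} is too small a family. Two of its edges always have $2$-adic valuations differing by exactly $2$, so it is never monochromatic for the coloring $n\mapsto(-1)^{\lfloor v_2(n)/2\rfloor}$. We use \eqref{eq:saunderson} only to show that a counterexample must be highly structured. Structured colorings are then ruled out by four other families, whose factorizations play no role.

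We now set up the reduction. Let $(\Psi_j)$ be a multiplicative F\o lner sequence of finite subsets of $\N$. After passing to a subsequence, the limit of $\E_{n\in\Psi_j}c(an)c(bn)$ exists for all $a,b\in\N$. It depends only on $a/b$, and is a positive definite function on $\Q_{>0}^\times$. Let $\M$ be the compact group of homomorphisms $f:\Q^\times\to S^1$ with $f(-1)=1$. By Bochner's theorem there is a probability measure $\sigma$ on $\M$ such that
\begin{equation}\label{eq:spectral}
\lim_{j\to\infty}\E_{n\in\Psi_j}c(an)c(bn)=\widehat\sigma(a/b),\qquad\text{where }\ \widehat\sigma(r):=\int_\M f(r)\,d\sigma(f).
\end{equation}
Call $(x,y,z)\in(\Q^\times)^3$ a \emph{rational brick} if $(|x|,|y|,|z|)$ is proportional to an Euler brick. If it is proportional to no monochromatic Euler brick, then \eqref{eq:signs} and \eqref{eq:spectral} give
\begin{equation}\label{eq:identity}
\widehat\sigma(x/y)+\widehat\sigma(y/z)+\widehat\sigma(z/x)=-1.
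\end{equation}
We will show that no probability measure satisfies \eqref{eq:identity} for all rational bricks outside finitely many proportionality classes.

\section{Notation and conventions}\label{sec:notation}
The symbol $\E_{a\in A}$ denotes the average over a finite set $A$, and $v_p$ is the $p$-adic valuation. The \emph{$Y$-smooth part} of $u\in\N$ is $\prod_{p\le Y}p^{v_p(u)}$.

A function $f\in\M$ is \emph{aperiodic} if it has mean zero on every infinite arithmetic progression in $\N$. It is \emph{finitely supported} if there are a Dirichlet character $\chi$ and $\tau\in\R$ such that $f(p)=\chi(p)p^{i\tau}$ outside a finite set of primes. The set $\Mf$ of finitely supported functions is a countable union of compact sets. We write $\sfin$ for the restriction of $\sigma$ to $\Mf$.

For rational numbers we write $r_\nu\rightsquigarrow r$ if $r_\nu\to r$ in $\R$ and in every $\Q_p$. For example,
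$$s_\nu:=\frac{\nu!}{(\nu!)^2+1}\rightsquigarrow0.$$
Finitely supported functions are continuous for this convergence:
\begin{equation}\label{eq:continuity}
f\in\Mf,\quad r_\nu\rightsquigarrow r\ne0\qquad\Longrightarrow\qquad f(r_\nu)\to f(r).
\end{equation}
Indeed, for large $\nu$ the number $r_\nu/r$ is a ratio of positive integers which are congruent modulo the modulus of $\chi$, and coprime to that modulus and to the exceptional primes. Then $f(r_\nu/r)=(r_\nu/r)^{i\tau}$.

We use three known facts.
\begin{enumerate}[(F1)]
\item If $f\in\M$ is not aperiodic, then $\sum_p\big(1-\operatorname{Re}(f(p)\overline{\chi(p)}p^{-i\tau})\big)/p<\infty$ for some Dirichlet character $\chi$ and some $\tau\in\R$. This is a consequence of Hal\'asz's theorem; see \cite{DD} and \cite[Section 2]{FH}.
\item Let $a_1,\dots,a_l\in\Q$ be distinct. Let $\Lambda$ be a coset of a finite-index subgroup of $\Z^2$ on which the forms $m+a_in$ are integers, and let $\mathcal B\subset\R^2$ be a bounded rectangle with nonempty interior on which they are positive. If $f_1,\dots,f_l\in\M$ and some $f_i$ is aperiodic, then
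$$\lim_{N\to\infty}\E_{(m,n)\in\Lambda\cap N\mathcal B}\prod_{i=1}^l f_i(m+a_in)=0.$$
This is the Gowers uniformity of aperiodic multiplicative functions \cite[Theorem 2.5]{FH} combined with the generalized von Neumann inequality \cite[Section 7]{GT}.
\item (Tur\'an--Kubilius inequality in a progression.) Let $\varphi_p\in[-\pi,\pi]$, and let $Q\in\N$ have no prime factor larger than $Y$. For every residue class $b$ modulo $Q$ we have, with an absolute implied constant,
$$\limsup_{N\to\infty}\ \E_{u\le N,\ u\equiv b\ (Q)}\Big|\sum_{p>Y}v_p(u)\varphi_p-\sum_{Y<p\le N}\frac{\varphi_p}{p}\Big|^2\ll\sum_{p>Y}\frac{\varphi_p^2}{p}.$$
The usual proof applies, because $Q$ is fixed and coprime to all the primes involved. Compare \cite[Lemma 2.5]{KMPT}.
\end{enumerate}

We next define the averages that we shall use. Fix distinct rationals $a_1,\dots,a_l$, and take positive integers
$$k=k_0<k_1<\dots<k_l<Y,\qquad H,\qquad N.$$
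We always assume $k$ so large that $k\ge2+2\max_i|a_i|$, that every $k!\,a_i$ is an integer, and that $v_p(a_i-a_j)=0$ whenever $p>k$ and $i\ne j$. Put
$$\Phi_i:=\Big\{\prod_{k_{i-1}<p\le k_i}p^{d_p}:1\le d_p\le H\Big\},\qquad Q:=(k!)^2\prod_{k<p\le Y}p^{H+1}.$$

\begin{lemma}\label{lem:CRT}
For each $q=(q_1,\dots,q_l)\in\Phi_1\times\dots\times\Phi_l$ there is a coset $\Lambda_q$ of $Q\Z^2$ such that, for all $(m,n)\in\Lambda_q$:
\begin{enumerate}[(i)]
\item $m\equiv1$ and $n\equiv0$ modulo $(k!)^2$;
\item each $m+a_in$ is an integer congruent to $1$ modulo $k!$, and $|m+a_in|$ has $Y$-smooth part $q_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Impose (i). This gives the congruence in (ii), so no prime $p\le k$ divides $m+a_in$. For $k_{i-1}<p\le k_i$, impose $n\equiv1$ and $m\equiv-a_i+p^{v_p(q_i)}$ modulo $p^{H+1}$. Then $v_p(m+a_in)=v_p(q_i)$, while $m+a_jn\equiv a_j-a_i\not\equiv0\pmod p$ for $j\ne i$. For $k_l<p\le Y$, impose $m\equiv1$ and $n\equiv0$ modulo $p^{H+1}$. These conditions define a single coset of $Q\Z^2$.
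\end{proof}
We abbreviate
\begin{equation}\label{eq:average}
\E^*:=\E_{q\in\Phi_1\times\dots\times\Phi_l}\ \E_{(m,n)\in\Lambda_q,\ N<m\le N+N/k,\ 0<n\le N/k}.
\end{equation}
By $\limsup^*$ we mean the iterated upper limit which is taken first in $N$, and then successively in $Y$, $H$, $k_l,\dots,k_1$ and $k$.

\section{Reducing to a spectral result}
Call a nonzero $R\in\Q(t)$ \emph{admissible} if its zeros and poles all have degree at most two over $\Q$, and it has a simple zero or a simple pole at some point of $\Q$. Our main spectral result says that linear constraints along admissible functions are inherited by the finitely supported part of a measure.

\begin{theorem}\label{thm:spectral}
Let $\sigma$ be a probability measure on $\M$. Let $R_1,\dots,R_d$ be admissible, and let $\mathcal T$ be a cofinite subset of $\Q$ containing none of their zeros or poles. Let $C\subset\mathbb C^d$ be the closed convex hull of
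$$\big\{\big(\widehat\sigma(R_1(t)),\dots,\widehat\sigma(R_d(t))\big):t\in\mathcal T\big\}.$$
Then $\big(\widehat{\sfin}(R_1(t)),\dots,\widehat{\sfin}(R_d(t))\big)\in C$ for every $t\in\mathcal T$.
\end{theorem}

To deduce Theorem~\ref{thm:main} we need two lemmas. The first extracts information from a family of bricks in which one edge dominates the other two.

\begin{lemma}\label{lem:cusp}
Let $x,y,z\in\Q(t)$ be nonzero. Suppose that $x/y$ has a simple pole at $t=0$, and that $y/z$ takes a finite nonzero value $r$ there. Let $\rho$ be a positive measure on $\Mf$ of mass at most $1$ such that
$$\widehat\rho\big(x(t)/y(t)\big)+\widehat\rho\big(y(t)/z(t)\big)+\widehat\rho\big(z(t)/x(t)\big)=-1$$
for all but finitely many $t\in\Q$. Then $\rho$ has mass $1$, and $f(r)=-1$ for $\rho$-almost every $f$.
\end{lemma}
\begin{proof}
Write $x/y=t^{-1}A(t)$ and $z/x=tB(t)$, where $A$ and $B$ are finite and nonzero at $0$. Take $t=qs_\nu$ with $q\in\N$ fixed. By \eqref{eq:continuity}, for each $f\in\Mf$ we have, as $\nu\to\infty$,
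$$f(x/y)=\overline{f(q)}f(A(0)/s_\nu)+o(1),\qquad f(z/x)=f(q)f(B(0)s_\nu)+o(1),\qquad f(y/z)=f(r)+o(1).$$
Average the hypothesis over $q\in\Psi_j$ and let $\nu\to\infty$. Separating the contribution of the constant function $\mathbf 1$, we get
$$\big|1+2\rho(\{\mathbf 1\})+\widehat\rho(r)\big|\le2\int_{f\ne\mathbf 1}\big|\E_{q\in\Psi_j}f(q)\big|\,d\rho(f).$$
By the F\o lner property, the integrand tends to zero pointwise as $j\to\infty$. Hence $\widehat\rho(r)=-1-2\rho(\{\mathbf 1\})\le-1$, which forces both conclusions.
\end{proof}

The second lemma supplies such families. Its proof is Fermat's method of producing a new point on a quartic curve from a tangent parabola.

\begin{lemma}\label{lem:families}
For every odd integer $j\ge3$ there are $x,y,z\in\Q(t)$ which form a rational brick for all but finitely many $t\in\Q$, such that $x/y$ has a simple pole at $0$ and $y/z$ takes the value
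$$r_j:=\frac{j^2-1}{2j}$$
at $0$.
\end{lemma}
\begin{proof}
For $b\in\Q(t)$ put
$$x=1-t^2b^2,\qquad y=t(b^2-1),\qquad z=2tb.$$
Then $z^2+x^2=(1+t^2b^2)^2$ and $y^2+z^2=t^2(b^2+1)^2$. So it is enough to find, for each odd $j\ge1$, functions $b,d\in\Q(t)$ with
\begin{equation}\label{eq:quartic}
d^2=(1-t^2b^2)^2+t^2(b^2-1)^2,\qquad b(0)=j,\qquad d(0)=1.
\end{equation}
For $j=1$ take $b=1$ and $d=1-t^2$.

Suppose that $(b,d)$ is a solution for $j$. The function $\gamma:=(b+1)^2/(d+1-t^2b^2)$ is regular at $0$. Define polynomials in a new variable $T$ by
\begin{align*}
\Delta(T)&:=1-t^2T^2+t^2\gamma(T-1)^2,\\
G(T)&:=(T+1)^2-2\gamma(1-t^2T^2)-t^2\gamma^2(T-1)^2.
\end{align*}
Expanding the square gives
\begin{equation}\label{eq:parabola}
\Delta(T)^2-(1-t^2T^2)^2-t^2(T^2-1)^2=-t^2(T-1)^2G(T).
\end{equation}
Dividing $d^2-(1-t^2b^2)^2=t^2(b^2-1)^2$ by $d+1-t^2b^2$ shows that $d=\Delta(b)$. Substituting this into the definition of $\gamma$ gives $G(b)=0$. The second root of $G$ is therefore
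$$b'=-b-\frac{2(1+t^2\gamma^2)}{1+2t^2\gamma-t^2\gamma^2},$$
and $b'(0)=-j-2$. The equation in \eqref{eq:quartic} is even in $b$, so by \eqref{eq:parabola} the pair $(-b',\Delta(b'))$ is a solution for $j+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:spectral}]
Suppose that the monochromatic Euler bricks fall into finitely many proportionality classes. Then in any family of rational bricks with $x/y$ a nonconstant rational function of $t$, the identity \eqref{eq:identity} holds for all but finitely many $t$.

For the family \eqref{eq:saunderson} we have
\begin{gather*}
x=-(t^2-1)(t^2-4t+1)(t^2+4t+1),\\
y=2t(t^2-3)(3t^2-1),\qquad z=8t(t^2-1)(t^2+1).
\end{gather*}
At $t=0$ the ratio $x/y$ has a simple pole, $z/x$ has a simple zero, and $y/z=-3/4$. Also $y/z$ has a simple pole at $t=1$. So all three ratios are admissible. For a suitable cofinite $\mathcal T$, the set $C$ of Theorem~\ref{thm:spectral} lies in the hyperplane where the coordinates sum to $-1$. Hence $\sfin$ also satisfies \eqref{eq:identity} along this family, for all $t\in\mathcal T$. By Lemma~\ref{lem:cusp}, $\sfin$ has mass $1$. That is, $\sigma=\sfin$.

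We can now apply Lemma~\ref{lem:cusp} to $\sigma$ itself and to the families of Lemma~\ref{lem:families}. It follows that $\sigma$-almost every $f$ satisfies $f(r_j)=-1$ for all odd $j\ge3$. However,
$$r_7\,r_{15}=\frac{24}{7}\cdot\frac{112}{15}=\frac{128}{5}=\Big(\frac{12}{5}\Big)^2\cdot\frac{40}{9}=r_5^2\,r_9.$$
Applying such an $f$ to both sides gives $1=-1$.
\end{proof}

\section{Proof of the spectral result}
We begin by showing that functions outside $\Mf$ behave randomly on linear forms, with respect to the averages \eqref{eq:average}.

\begin{prop}\label{prop:linear}
Let $f\in\M\setminus\Mf$. Let $a_1,\dots,a_l\in\Q$ be distinct, and let $e_1,\dots,e_l$ be integers with $e_j=\pm1$ for some $j$. Then
$$\limsup\nolimits^*\Big|\E^*\prod_{i=1}^lf(m+a_in)^{e_i}\Big|=0.$$
\end{prop}
\begin{proof}
If $f$ is aperiodic, then so is $f^{e_j}$, and the limit in $N$ is already zero by (F2).

Otherwise take $\chi$ and $\tau$ from (F1). Define $f_0\in\M$ by $f_0(p)=f(p)\overline{\chi(p)}p^{-i\tau}$ if $\chi(p)\ne0$, and $f_0(p)=1$ otherwise. Write $f_0(p)=e^{i\varphi_p}$ with $|\varphi_p|\le\pi$. Then $\sum_p\varphi_p^2/p<\infty$. Since $f\notin\Mf$, we have $f_0(p)\ne1$ for infinitely many $p$.

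Let $k$ be so large that the modulus of $\chi$ divides $k!$, and put $u_i=m+a_in$. On the support of $\E^*$ we have $1\le u_i\le2N$ and $u_i=N(1+O(1/k))$. By Lemma~\ref{lem:CRT},
$$f(u_i)=u_i^{i\tau}\,f_0(q_i)\exp\Big(i\sum_{p>Y}v_p(u_i)\varphi_p\Big).$$
For fixed $q$ and $n$, the number $u_i$ runs over a proportion $\gg1/k$ of a residue class modulo $Q$ in $[1,2N]$. Put $\kappa=N^{i\tau}\exp(i\sum_{Y<p\le2N}\varphi_p/p)$, which does not depend on $q$, $m$ or $n$. Then (F3) gives
$$\limsup_{N\to\infty}\E^*\big|f(u_i)-\kappa f_0(q_i)\big|\ll\frac1k+\Big(k\sum_{p>Y}\frac{\varphi_p^2}{p}\Big)^{1/2},$$
with a constant depending only on $\tau$ and the $a_i$. The right side tends to zero when $Y\to\infty$ and then $k\to\infty$.

The $q_i$ are independent, so it remains to bound
$$\big|\E_{q_j\in\Phi_j}f_0(q_j)\big|=\prod_{k_{j-1}<p\le k_j}\big|\E_{1\le d\le H}f_0(p)^d\big|.$$
Once $k_j$ is large in terms of $k_{j-1}$, some prime in this range has $f_0(p)\ne1$, and the product tends to zero as $H\to\infty$.
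\end{proof}

We now bring in the affine group. Let $\mathcal Z$ be the set of algebraic numbers of degree at most two. For $\zeta\in\mathcal Z$ define the binary form
$$\Nm_\zeta(m,n):=\operatorname{Norm}_{\Q(\zeta)/\Q}(m+\zeta n),$$
which has degree $\deg\zeta$. Let $\Aff$ be the group of maps $g(\zeta)=\alpha\zeta+\beta$ with $\alpha\in\Q^\times$ and $\beta\in\Q$. It acts on $\mathcal Z$, and
\begin{equation}\label{eq:equivariance}
\Nm_{g(\zeta)}(m,n)=\Nm_\zeta(m+\beta n,\alpha n).
\end{equation}
Let $\Omega=(S^1)^{\mathcal Z}$, with coordinate functions $X_\zeta$. The group $\Aff$ acts on $\Omega$ by permuting the coordinates. We write $T_g$ for the corresponding operators on functions, so that $T_gX_\zeta=X_{g(\zeta)}$ and $T_gT_h=T_{gh}$.

Write an admissible $R$ as a constant times $\prod_{\theta\in\Theta}P_\theta^{e_\theta}$, where $\Theta$ contains one root of each irreducible factor and $P_\theta$ is the monic minimal polynomial of $\theta$. Put $e_\infty=-\sum_{\theta}e_\theta\deg\theta$. Factoring each $P_\theta$ over its roots gives
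\begin{equation}\label{eq:expansion}
R\Big(t+\frac nm\Big)=R(t)\,\Nm_0(m,n)^{e_\infty}\prod_{\theta\in\Theta}\Nm_{1/(t-\theta)}(m,n)^{e_\theta}
\end{equation}
for $t\in\Q\setminus\Theta$. Accordingly we define a function on $\Omega$ by
$$X_{R,t}:=X_0^{e_\infty}\prod_{\theta\in\Theta}X_{1/(t-\theta)}^{e_\theta}.$$
The next proposition is the heart of the proof. Apart from invariance, it assumes nothing about the coordinates $X_\zeta$ with $\zeta$ irrational.

\begin{prop}\label{prop:affine}
Let $\mu$ be an $\Aff$-invariant probability measure on $\Omega$. Suppose that
\begin{equation}\label{eq:random}
\int\prod_{i=1}^lX_{a_i}^{e_i}\,d\mu=0\quad\text{whenever the $a_i\in\Q$ are distinct, $e_i\in\Z$, and some $e_i=\pm1$.}
\end{equation}
Then $\int X_{R,t_\nu}\,d\mu\to0$ for every admissible $R$ and every sequence of distinct $t_\nu\in\Q\setminus\Theta$.
\end{prop}
\begin{proof}
We use a finitary form of zero entropy. Call a measurable function $D$ on $\Omega$ with $|D|\le1$ \emph{compressible} if for each $\varepsilon>0$ there is a finite $S\subset\Aff$ with the following property. Whenever $F\subset\Aff$ is finite and nonempty with $|FS|\le2|F|$, there are a finite measurable partition $\mathcal P$ of $\Omega$ and $\mathcal P$-measurable functions $(D_g)_{g\in F}$, bounded by $1$, such that
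$$\log|\mathcal P|\le\varepsilon|F|\qquad\text{and}\qquad\E_{g\in F}\|T_gD-D_g\|_{L^1(\mu)}\le\varepsilon.$$
This property persists if $S$ is enlarged, or if $D$ is replaced by $\overline D$.

\begin{claim}\label{claim:compress}
Let $G_1,\dots,G_r$ be measurable functions bounded by $1$. For each $i$, let $(h_i(\nu))_{\nu\ge1}$ be a sequence in $\Aff$ taking each value only finitely often. If $U_\nu:=\prod_iT_{h_i(\nu)}G_i$ converges weakly in $L^2(\mu)$ to $U$, then $U$ is compressible.
\end{claim}
\begin{proof}
Clearly $|U|\le1$. Let $0<\varepsilon<1$ and $\delta=\varepsilon/7$. Choose finite-valued functions $G_i'$ with $|G_i'|\le1$ and $|G_i-G_i'|\le\delta/r$, and let $\xi$ be the finite partition they generate. Put $U_\nu'=\prod_iT_{h_i(\nu)}G_i'$, so that $|U_\nu-U_\nu'|\le\delta$.

After passing to a subsequence, the sets $S_\nu=\{h_1(\nu),\dots,h_r(\nu)\}$ are pairwise disjoint, and $|\langle U_\nu-U,U_{\nu'}-U\rangle|\le\delta^2$ for $\nu\ne\nu'$. For any finite set $I$ of at least $4/\delta^2$ indices we then have $\|\E_{\nu\in I}U_\nu-U\|_2^2\le4/|I|+\delta^2\le2\delta^2$. Hence
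\begin{equation}\label{eq:anyaverage}
\|\E_{\nu\in I}U_\nu'-U\|_1\le3\delta.
\end{equation}
Choose $\eta\in(0,1)$ with $\eta\log|\xi|\le\delta$. Choose $M$ so large that $M$ independent trials, each with success probability at least $\eta^r$, produce at least $4/\delta^2$ successes with probability at least $1-\delta$. Let $S=S_1\cup\dots\cup S_M$.

Suppose that $|FS|\le2|F|$. Let $A$ be a random subset of $FS$, containing each element independently with probability $\eta$. Let $\mathcal P$ be the partition generated by the functions $T_hG_i'$ with $h\in A$ and $i\le r$. Then $\log|\mathcal P|\le|A|\log|\xi|$, so the expected value of $\log|\mathcal P|/|F|$ is at most $2\delta$. For $g\in F$ put
$$I_g=\{\nu\le M:gS_\nu\subseteq A\},\qquad D_g=\E_{\nu\in I_g}T_gU_\nu',$$
with $D_g=0$ if $I_g$ is empty. Each $D_g$ is $\mathcal P$-measurable. The sets $gS_\nu$ are disjoint, so $|I_g|\ge4/\delta^2$ with probability at least $1-\delta$. By \eqref{eq:anyaverage} and the invariance of $\mu$, the expected value of $\|T_gU-D_g\|_1$ is at most $3\delta+2\delta$. Thus some choice of $A$ gives
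$$\frac{\log|\mathcal P|}{|F|}+\E_{g\in F}\|T_gU-D_g\|_1\le7\delta=\varepsilon.\qedhere$$
\end{proof}

Let $\theta_1,\dots,\theta_J$ be the irrational elements of $\Theta$, with Galois conjugates $\theta_j'$, and put $P_j=P_{\theta_j}$. Define $g_j(t)\in\Aff$ by
$$g_j(t):\zeta\longmapsto\frac{t+\zeta}{P_j(t)}.$$
This map sends $-\theta_j'$ to $1/(t-\theta_j)$. Therefore
$$X_{R,t}=L(t)\prod_{j=1}^JT_{g_j(t)}G_j,\qquad G_j:=X_{-\theta_j'}^{e_{\theta_j}},\qquad L(t):=X_0^{e_\infty}\prod_{\theta\in\Theta\cap\Q}X_{1/(t-\theta)}^{e_\theta}.$$
Since $R$ is admissible, there is $\theta_0\in\Theta\cap\Q$ with $e_{\theta_0}=\pm1$. If $J=0$ we are done by \eqref{eq:random}. So assume that $J\ge1$, and suppose for a contradiction that $|\int X_{R,t_\nu}\,d\mu|$ is bounded away from zero along a subsequence.

\medskip
\textbf{Step 1: Making the quadratic factors compressible.} We show that there are compressible $D_1,\dots,D_J$ such that, along a further subsequence,
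\begin{equation}\label{eq:replaced}
\liminf_{\nu\to\infty}\Big|\int L(t_\nu)\prod_{j=1}^JT_{g_j(t_\nu)}D_j\,d\mu\Big|>0.
\end{equation}
We replace the $G_j$ one at a time. Suppose that $G_1,\dots,G_{j-1}$ have been replaced, and put
$$U_\nu=T_{g_j(t_\nu)}^{-1}\Big(L(t_\nu)\prod_{i<j}T_{g_i(t_\nu)}D_i\prod_{i>j}T_{g_i(t_\nu)}G_i\Big).$$
By invariance, $|\int G_jU_\nu\,d\mu|$ stays bounded away from zero. So along a subsequence $U_\nu$ converges weakly to some $U\ne0$.

Each factor of $L(t)$ has the form $T_hX_0^e$ with $h$ a translation, and the slope of $g_j(t)^{-1}h$ is $P_j(t)$. For $i\ne j$, the slope of $g_j(t)^{-1}g_i(t)$ is $P_j(t)/P_i(t)$. These slopes are nonconstant rational functions, so they take each value only finitely often along $(t_\nu)$. By Claim~\ref{claim:compress}, $U$ is compressible. Taking $D_j=\overline U$ gives $\int D_jU_\nu\,d\mu\to\|U\|_2^2>0$, which completes the replacement.

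\medskip
\textbf{Step 2: A F\o lner set on which the linear factors do not repeat.} Fix $\varepsilon>0$, and choose one finite set $S$ witnessing the compressibility of all the $D_j$ for this $\varepsilon$. For the moment regard $t$ as an indeterminate. Let $V\subset\Q(t)$ be the $\Q$-span of the functions $1/P_j$ and $t/P_j$ for $1\le j\le J$, and consider the group
$$\Gamma=\{\zeta\mapsto\alpha\zeta+\omega:\ \alpha\in\Q^\times,\ \omega\in V\}.$$
If $s\in\Aff$ is the map $\zeta\mapsto\alpha\zeta+\beta$, then
$$g_jsg_j^{-1}:\zeta\longmapsto\alpha\zeta+\frac{(1-\alpha)t+\beta}{P_j(t)}.$$
Thus $\Sigma:=\bigcup_jg_jSg_j^{-1}$ is a finite subset of $\Gamma$. The group $\Gamma$ is infinite and solvable, hence amenable. So there is a finite $W\subset\Gamma$ with
$$|W\Sigma|\le2|W|\qquad\text{and}\qquad|W|\ge1/\varepsilon.$$

For $w\in W$ given by $\zeta\mapsto\alpha\zeta+\omega$, put
$$a_w:=w\Big(\frac1{t-\theta_0}\Big)=\frac{\alpha}{t-\theta_0}+\omega.$$
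No element of $V$ has a rational pole, so $a_w$ has residue $\alpha\ne0$ at $\theta_0$. It follows that the functions $a_w$ are pairwise distinct. They also differ from all the functions $w'(0)$ and $w'(1/(t-\theta))$ with $w'\in W$ and $\theta\in(\Theta\cap\Q)\setminus\{\theta_0\}$, because these are regular at $\theta_0$.

Now specialize to $t=t_\nu$, with $\nu$ so large that these finitely many inequations remain true. Evaluation at $t_\nu$ is a homomorphism $\Gamma\to\Aff$. It is injective on $W$, and we identify $W$ with its image. Put $L_w=T_wL(t_\nu)$. This is a monomial in coordinates with rational indices. The coordinate $X_{a_w}$ occurs in $L_w$ with exponent $\pm1$, and occurs in no other $L_{w'}$. By \eqref{eq:random}, $L_w$ is orthogonal to every Laurent monomial in the other $L_{w'}$. By the Stone--Weierstrass theorem, its conditional expectation given all the other $L_{w'}$ is zero. So $(L_w)_{w\in W}$, in any order, is a martingale difference sequence bounded by $1$.

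\medskip
\textbf{Step 3: Concentration.} The sets $F_j=Wg_j(t_\nu)$ satisfy $|F_jS|\le2|F_j|$. Apply the compressibility of $D_j$ with $F=F_j$, and let $\mathcal P$ be the common refinement of the $J$ resulting partitions. Then $\log|\mathcal P|\le J\varepsilon|W|$, and there are $\mathcal P$-measurable functions $c_w$, bounded by $1$, with
$$\E_{w\in W}\Big\|\prod_{j=1}^JT_{wg_j(t_\nu)}D_j-c_w\Big\|_1\le J\varepsilon.$$
By the invariance of $\mu$,
\begin{equation}\label{eq:beforeazuma}
\Big|\int L(t_\nu)\prod_{j=1}^JT_{g_j(t_\nu)}D_j\,d\mu\Big|\le J\varepsilon+\frac1{|W|}\int\Big|\sum_{w\in W}c_wL_w\Big|\,d\mu.
\end{equation}
For constants $b_w$ with $|b_w|\le1$, the Azuma--Hoeffding inequality gives
$$\int\exp\Big(\lambda\operatorname{Re}\sum_{w\in W}b_wL_w\Big)\,d\mu\le\exp(\lambda^2|W|/2)\qquad(\lambda\in\R).$$
By Jensen's inequality, the maximum of $\operatorname{Re}\sum_wb_wL_w$ over $B$ choices of $(b_w)$ therefore has integral at most $\sqrt{2|W|\log B}$. We apply this to the at most $|\mathcal P|$ values taken by the vector $(c_w)_{w\in W}$, each multiplied by $\pm1$ and $\pm i$. The right side of \eqref{eq:beforeazuma} is then at most
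$$J\varepsilon+2\Big(\frac{\log(4|\mathcal P|)}{|W|}\Big)^{1/2}\le J\varepsilon+2\sqrt{(J+2)\varepsilon}.$$
This holds for all large $\nu$, and it contradicts \eqref{eq:replaced} when $\varepsilon$ is small.
\end{proof}

It remains to combine the two propositions.

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Let $\mathcal K$ be the set of Borel probability measures $\mu$ on $\M\times\Omega$ which have first marginal $\sigma$ and satisfy the following conditions.
\begin{enumerate}[(a)]
\item For all $t\in\mathcal T$ and $g\in\Aff$, the vector $\big(\int f(R_i(t))\,T_gX_{R_i,t}\,d\mu\big)_{i\le d}$ lies in $C$.
\item For all $\zeta\in\mathcal Z$, we have $\int1_{\Mf}(f)\,|X_\zeta-X_0^{\deg\zeta}|\,d\mu=0$.
\item We have $\int h(f)\prod_iX_{a_i}^{e_i}\,d\mu=0$ for all $a_i,e_i$ as in \eqref{eq:random} and all bounded Borel functions $h$ vanishing on $\Mf$.
\end{enumerate}
If $h$ is a bounded Borel function on $\M$ and $G$ is continuous on $\Omega$, then $\mu\mapsto\int h(f)G\,d\mu$ is weak-$*$ continuous on the measures with first marginal $\sigma$. To see this, approximate $h$ in $L^1(\sigma)$ by continuous functions. Hence $\mathcal K$ is compact and convex. It is also preserved by the action of $\Aff$ on the second coordinate, since this action preserves $\deg\zeta$.

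\medskip
\textbf{Step 1: The set $\mathcal K$ is nonempty.} Enumerate $\Q=\{a_1,a_2,\dots\}$. Given $l$, apply Proposition~\ref{prop:linear} to $a_1,\dots,a_l$, and use Fatou's lemma once for each upper limit. This provides parameters with $k\ge l$ for which the average $\E_l^*$ defined by \eqref{eq:average} satisfies
\begin{equation}\label{eq:stage}
\int_{\M\setminus\Mf}\Big|\E^*_l\prod_{i=1}^lf(m+a_in)^{e_i}\Big|\,d\sigma(f)\le\frac1l
\end{equation}
for all $(e_i)\in\{-l,\dots,l\}^l$ having an entry $\pm1$. Choose $f$ according to $\sigma$, and independently choose $(m,n)$ according to $\E_l^*$. Let $\mu_l$ be the law of
$$\big(f,\ (f(\Nm_\zeta(m,n)))_{\zeta\in\mathcal Z}\big),$$
with the convention $f(0)=1$. We check that any weak-$*$ limit point of $(\mu_l)$ lies in $\mathcal K$.

Condition (c) follows from \eqref{eq:stage}. By Lemma~\ref{lem:CRT}(i) and the bound $0<n/m\le1/k$, we have $n/m\rightsquigarrow0$ as $l\to\infty$, however $(m,n)$ is chosen in the support of $\E_l^*$. So for each fixed $\zeta$,
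$$\Nm_\zeta(m,n)/m^{\deg\zeta}\rightsquigarrow1.$$
In particular $\Nm_\zeta(m,n)\ne0$ for large $l$. Condition (b) now follows from \eqref{eq:continuity} and dominated convergence.

For (a), let $g(\zeta)=\alpha\zeta+\beta$ and $t'=t+\alpha n/(m+\beta n)$. Since $t'\to t$ uniformly and $\mathcal T$ is cofinite, we have $t'\in\mathcal T$ for large $l$. By \eqref{eq:equivariance} and \eqref{eq:expansion},
$$\Big(\int f(R_i(t))\,T_gX_{R_i,t}\,d\mu_l\Big)_{i\le d}=\E_l^*\big(\widehat\sigma(R_i(t'))\big)_{i\le d}\in C.$$
As $C$ is closed, (a) passes to the limit.

\medskip
\textbf{Step 2: Passing to an invariant measure.} The group $\Aff$ is amenable, so it fixes some $\mu\in\mathcal K$. Disintegrate $\mu=\int\delta_f\times\mu_f\,d\sigma(f)$. Since $\Aff$ is countable, $\mu_f$ is invariant for $\sigma$-almost every $f$. By (c), for $\sigma$-almost every $f\notin\Mf$ the measure $\mu_f$ satisfies the countably many conditions \eqref{eq:random}. By (b) and the definition of $e_\infty$, we have $X_{R_i,t}=1$ almost everywhere on $\Mf\times\Omega$. So (a), with $g$ the identity, says that
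\begin{equation}\label{eq:final}
\Big(\widehat{\sfin}(R_i(t))+\int_{\M\setminus\Mf}f(R_i(t))\int_\Omega X_{R_i,t}\,d\mu_f\,d\sigma(f)\Big)_{i\le d}\in C\qquad(t\in\mathcal T).
\end{equation}
Fix $t\in\mathcal T$, and apply \eqref{eq:final} at the distinct points $t+s_\nu$, which lie in $\mathcal T$ for large $\nu$. The double integral tends to zero by Proposition~\ref{prop:affine} and dominated convergence. The first term tends to $\widehat{\sfin}(R_i(t))$ by \eqref{eq:continuity}. Since $C$ is closed, the theorem follows.
\end{proof}

\section{AI acknowledgement}
The argument and the text of this article were produced by Claude, an AI model. The proof relies on no computer calculation.

\end{document}
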